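\documentclass[10pt,notitlepage]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\Sp{\operatorname{Sp}}
\def\SL{\operatorname{SL}}
\def\GL{\operatorname{GL}}
\def\tr{\operatorname{tr}}
\def\Tor{\operatorname{Tor}}
\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\F{\mathbf{F}}
\def\M{\mathcal{M}_{g,1}}
\def\I{\mathcal{I}_{g,1}}
\def\C{\mathcal{C}}
\def\g{\mathfrak{g}}
\def\tH{\widetilde{H}}
\begin{document}
\title{The homology of the level $d$ mapping class group\\ away from small primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
We compute the $k$-th homology group of the level $d$ mapping class group of a surface with one boundary component, for every $k$ and every $d$, after inverting the primes up to $3k+3$. The genus is assumed to be large in terms of $k$ alone. The answer is the homology of an explicit product of Eilenberg--MacLane spaces with a wedge of Moore spaces.
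\end{abstract}
\tableofcontents

\section{Introduction}
Let $\Sigma_{g,1}$ be a compact connected oriented surface of genus $g$ whose boundary is a circle, and let $\M$ be its mapping class group. The action on $V_g:=H_1(\Sigma_{g,1};\Z)$ maps $\M$ onto $\Gamma_g:=\Sp(2g;\Z)$, with kernel the Torelli group $\I$. Write $\Gamma_g[d]$ for the subgroup of matrices congruent to the identity modulo $d$. Its preimage $\M[d]$ is the level $d$ mapping class group.

This paper computes the homology of $\M[d]$, torsion included, for all levels and all degrees $k$, provided that the genus is large and the primes up to $3k+3$ are inverted.

The subject began in degree one. McCarthy \cite{Mc} and Hain \cite{Hain} showed that the abelianizations of the level $d$ mapping class groups are finite for $g\ge3$. Farb \cite[Section 5]{Fa} asked for their first and second integral homology groups. For odd level, the first group is as follows (see also Perron \cite{Pe}).
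\begin{theorem}[Sato \cite{Sa}, Putman \cite{Pu1}]\label{sato}
If $g\ge3$ and $d$ is odd, then
\[H_1(\M[d];\Z)\cong(\Z/d)^{(4g^3+5g)/3}.\]
\end{theorem}
Sato also settled $d=2$, and Putman \cite{Pu2} treated all $d$ not divisible by $4$. In higher degrees, Putman \cite{Pu3} proved that $\M[d]$ has the stable rational homology of $\M$. Putman and Sam \cite{PS} proved representation stability for the integral groups, which does not determine them. We know of no computation in the literature, in any degree $k\ge2$, of their torsion at the primes dividing $d$. The closest result concerns $\SL(n;\Z)$. Building on Calegari and Emerton \cite{CE} and Calegari \cite{Ca}, Randal-Williams \cite{RW} described the stable mod $p$ cohomology of its level $p^m$ subgroups in degrees below $p$.

The sections are arranged as follows. Section \ref{modules} contains the representation theory we need. In Section \ref{symp}, we study a space built from $\Gamma_g[d]$ and the stable mapping class group. Its homology accounts for the Eilenberg--MacLane spaces in the answer, and the orders of their homotopy groups come from a $p$-adic regulator. In Section \ref{torelli}, we obtain the necessary information on the Torelli group modulo $p$. There we follow the strategy used by Kupers and Randal-Williams \cite{KRW} over $\Q$, and rely on the finiteness theorem of Gaifullin \cite{Ga}. In Section \ref{proof}, we combine the two and compute the Bockstein homomorphisms.

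To state the main theorem, fix $k\ge1$ and put $P_g(t):=\sum_{j\le k}\dim H^j(\I;\Q)\,t^j$. This polynomial is known for $g\ge4k+4$, since the ring $H^*(\I;\Q)$ has an explicit presentation in that range \cite{KRW,Ga}. Define integers $n_j=n_j(g)$ by
\begin{equation}\label{nj}
1+(1+t)\sum_{j=1}^kn_jt^j\equiv(1+t)^{2g^2+g}\,P_g(t)\prod_{i\ge1}\frac{1-t^{4i}}{1+t^{4i-1}}\pmod{t^{k+1}}.
\end{equation}
For $d=\prod_\ell\ell^{m_\ell}$, where $\ell$ runs over the prime divisors of $d$, put
\[
A_i(d):=\bigoplus_{\ell\mid d}\Z\big/\ell^{(4i-1)m_\ell-2i}(\ell^{2i}-1),\qquad
X_d:=\prod_{i\ge1}K(\Z,2i)\times K(A_i(d),4i-2).
\]
\begin{theorem}\label{main}
Let $k\ge1$ and $R:=\Z[1/(3k+3)!]$. There is an integer $g_0(k)$ such that, for all $g\ge g_0(k)$ and all $d\ge2$,
\[
H_k(\M[d];R)\cong H_k(X_d;R)\oplus\bigoplus_{j=1}^kH_{k-j}(X_d;R/d)^{n_j}.
\]
\end{theorem}
The right side is the homology of the product of $X_d$ with a wedge of Moore spaces, $n_j$ of them of type $(\Z/d,j)$. The first two Betti numbers of $\I$ are $b_1=\binom{2g}{3}$ and $b_2=\binom{b_1}{2}-g^2(4g^2-1)/3-1$. Thus $n_1=(4g^3+5g)/3$, in agreement with Theorem \ref{sato}. For $k=2$, we obtain:
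\begin{corollary}
Let $R=\Z[1/210]$. For $g\ge g_0(2)$ and all $d\ge2$,
\[
H_2(\M[d];R)\cong R\oplus(R/d)^{n_2}\oplus\bigoplus_{\ell\mid d}R\big/|\SL(2;\Z/\ell^{m_\ell})|,
\]
where $n_2=\binom{n_1}{2}-n_1-g^2(4g^2-1)/3-1$.
\end{corollary}
We do not treat the primes up to $3k+3$ or closed surfaces, and our bound $g_0(k)$ is not effective. Some restriction on the primes is needed, since $H_1(\M[2];\Z)$ has elements of order $8$ by \cite{Sa}.

\medskip
\noindent\textbf{Conventions.} From now on, $N:=k+1$ and $p$ is a prime with $p>3N$. In particular $p\ge7$. Coefficients are in $\F_p$ unless they are shown, and $\Z_p$ denotes the $p$-adic integers. Cohomology of profinite groups is continuous. We say that $g$ is \emph{large} if it exceeds a bound that depends on $k$, but not on $p$ or $d$. Put $B:=B\Gamma_\infty^+$. This space is simply connected, and the homotopy fiber $\mathcal{A}$ of $B\Gamma_\infty\to B$ is acyclic.

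\section{Modules over the symplectic groups}\label{modules}
In this section, we show that stable coinvariants detect the modules which occur later, and that they are exact on tensors of order less than $p$. Constructions of this kind are due to Djament and Vespa \cite{Dj,DV}.

\subsection{Stable coinvariants}
Consider the category of lattices isometric to some $V_g$, with form-preserving linear maps. By a \emph{module} we mean a functor $F$ from this category to abelian groups. Put $F(V\oplus V_\infty):=\varinjlim F(V\oplus V_n)$, and call $F$ \emph{negligible} if $F(V_\infty)=0$. Unless a genus is specified, exactness and injectivity are understood modulo negligible modules. They are then statements about the $\Gamma_\infty$-modules $F(V_\infty)$.

Let $\Sigma F(V):=F(V_1\oplus V)$, and let $DF$ be the cokernel of $F\to\Sigma F$. The kernel of this map is negligible, so $D$ is exact. We say that $F$ has \emph{degree} at most $n$ if $D^{n+1}F$ is negligible. Define modules
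\[\Phi_iF(V):=H_i(\Gamma_\infty;F(V\oplus V_\infty)).\]
The functors $\Phi_i$ kill negligible modules and give long exact sequences. There is a natural map $\eta:F\to\Phi_0F$.

\begin{lemma}\label{phi}
The functor $\Phi_i$ commutes with $D$, and $\Phi_iF$ is zero if it is negligible. If $F$ has degree at most $n$, then $\ker\eta$ has degree at most $n-1$.
\end{lemma}
\begin{proof}
Absorbing $V_1$ into $V_\infty$ gives a left inverse of $\Phi_iF(V)\to\Phi_iF(V_1\oplus V)=\Phi_i\Sigma F(V)$. This proves the first sentence.

For the second, put $F':=D^nF$. The map $F'(V_\infty)\to F'(V_h\oplus V_\infty)$ is bijective for every $h$, and $\Gamma_h$ fixes its image. So $\Gamma_\infty$ acts trivially on $F'(V_\infty)$, and $D^n\eta:F'\to\Phi_0F'$ is an isomorphism modulo negligible modules.
\end{proof}

Call $F$ \emph{tame} if there is an $h$ such that, for all $g\ge h$, the group $F(V_g)$ is finitely generated, it is spanned by images of $F(V_h)$, and transvections act on it unipotently. For $g\ge r$, any $r$ vectors of $V_g$ lie in a copy of $V_r$. Hence $\Sigma F$ and $DF$ are tame if $F$ is.

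\begin{lemma}\label{detect}
If $F$ is tame and $\Phi_0F=0$, then $F(V_g)=0$ for all but finitely many $g$.
\end{lemma}
\begin{proof}
We may assume $h\ge2$. If the conclusion fails, then $F(V_g)\ne0$ for all $g\ge h$. Choose a simple quotient $L$ of the $\Gamma_g$-module $F(V_g)$. It is a finite vector space over some prime field $\F_\ell$, on which transvections have $\ell$-power order. By Mennicke \cite{Me}, the $n$-th powers of transvections generate $\Gamma_g[n]$, so the action factors through some $\Sp(2g;\Z/\ell^r)$. A normal $\ell$-subgroup acts trivially on $L$, so it factors through $\Sp(2g;\F_\ell)$. The simple modules of this group in characteristic $\ell$ are highest weight modules. They are self-dual, because the Weyl group contains $-1$.

The image of $F(V_h)$ in $L$ is nonzero and is fixed by the group $\Gamma_{g-h}$ of $V_h^\perp$. By self-duality, $L$ has nonzero $\Gamma_{g-h}$-coinvariants. Thus the finitely generated groups $C_n:=F(V_h\oplus V_n)_{\Gamma_n}$ are all nonzero.

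For $n\ge2h$, every embedding $V_h\to V_h\oplus V_{n+1}$ can be moved into $V_h\oplus V_n$ by $\Gamma_{n+1}$. So the maps $C_n\to C_{n+1}$ are eventually surjective, and therefore eventually bijective. Hence $\Phi_0F(V_h)\ne0$.
\end{proof}

\begin{remark}\label{uniform}
A module restricts to an FI-module along $S\mapsto V_1^{\oplus S}$. If $DF$ is generated in bounded degree as an FI-module, so is $F$. Hence a tame module of finite degree is a finitely generated FI-module, once its values in low genus are replaced by zero. By Noetherianity \cite{CEFN}, it is finitely presented and has torsion at only finitely many primes. So the kernel and cokernel of multiplication by $p$ are presented in degrees bounded independently of $p$.

By \cite{CMNR}, sums, extensions, kernels and cokernels of FI-modules presented in degrees at most $n$ are presented in degrees bounded in terms of $n$. A negligible one vanishes beyond such a bound. Whenever we pass below from ``negligible'' to ``zero for large $g$'', the module is built by boundedly many of these operations from finitely many tame modules of finite degree that do not depend on $p$. The bound on $g$ is therefore independent of $p$.
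\end{remark}

\subsection{Tensor modules modulo $p$}
Write $\bar V:=V\otimes\F_p$. For $n<p$, let $\C_n$ be the smallest class of $\F_p$-linear modules which contains the negligible ones and the $\bar V^{\otimes m}$ with $m\le n$, and is closed under subquotients and extensions. It is preserved by $\Sigma$.

For $m<p$, a transvection acts on $\bar V^{\otimes m}$ as the exponential of the corresponding element of the Lie algebra $\g:=\mathfrak{sp}(\bar V)\cong\operatorname{Sym}^2\bar V$, and that element acts as its logarithm. So submodules and maps of sums of these tensor powers are compatible with $\g$. For the same reason, the invariant $m$-linear forms are those of the algebraic group. For $g\ge m$, they have a basis indexed by the perfect matchings of $\{1,\dots,m\}$, by \cite{DP}.

We will prove in this subsection:
\begin{proposition}\label{tensor}
Let $n<p$.
\begin{enumerate}
\item For $F\in\C_n$ and $0<i<p-1-n/2$, we have $H_i(\mathcal{A};F(V\oplus V_\infty))=0$ and $\Phi_iF\cong H_i(B)\otimes\Phi_0F$.
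\item The functor $\Phi_0$ preserves $\C_n$ and is exact on it. The map $\eta$ is injective for $F\in\C_n$.
\item If an $\F_p$-linear module $F$ has finite degree and $\Phi_0F\in\C_n$, then $F\in\C_n$.
\end{enumerate}
\end{proposition}
We first record a consequence.
\begin{corollary}\label{free}
Let $F_0,\dots,F_N\in\C_n$ be modules of the kind described in Remark \ref{uniform}. Suppose that a connected graded algebra $S$ of finite type acts on $\bigoplus_jF_j(V)^\vee$, naturally in $V$. If $\bigoplus_j\Phi_0F_j(V)^\vee$ is $S$-free in degrees at most $N$ for all $V$, then so is $\bigoplus_jF_j(V_g)^\vee$ for large $g$.
\end{corollary}
\begin{proof}
Freeness in these degrees means that $\Tor_1^S(\F_p,-)$ vanishes in them. By the bar complex, this group is dual to the homology of a complex whose terms are finite sums of the $F_j$. That homology is killed by $\Phi_0$, so it is negligible by Proposition \ref{tensor}(2).
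\end{proof}

The proposition rests on two lemmas. In characteristic zero, the first is in Sam and Snowden \cite{SS}.
\begin{lemma}\label{simple}
Every object of $\C_n$ has finite length. Every simple object $L$ embeds in a direct summand $T$ of some $\bar V^{\otimes m}$, $m\le n$, with $T/L\in\C_{m-2}$.
\end{lemma}
\begin{proof}
Let $K^m\subset\bar V_\infty^{\otimes m}$ be the common kernel of all contractions. Let $L^m\subset K^m$ be the span of the tensors $v_1\otimes\dots\otimes v_m$ with $v_s\in V_\infty$ pairwise orthogonal. Denote the symplectic basis by $a_i,b_i$. Writing $v_s=(v_s+a_{r+s})-a_{r+s}$ with $r\gg0$ and expanding, we see that $a_1\otimes\dots\otimes a_m$ generates $L^m$.

We show $K^m=L^m$ by induction. This is clear for $m\le1$. For $m=2$, the tensors $(a_i+b_j)\otimes(b_i+a_j)$, $i\ne j$, show that $L^2$ has codimension one. Let $m\ge3$, and let $x\in K^m$ be supported on $V_g$. Take linear maps $\tau_0,\dots,\tau_r$ from $V_g$ to mutually orthogonal copies of $V_g$, which multiply the form by integers with sum zero. Then $(\sum\tau_i)^{\otimes m}x\in L^m$. In the expansion, a term involving more than one $\tau_i$ lies in a tensor product of lower $K^{m'}$ with orthogonal supports. It lies in $L^m$ by induction. Hence $\sum_i\tau_i^{\otimes m}x\in L^m$.

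Taking the inclusion and one anti-isometry $\tau$ gives $\tau^{\otimes m}x\equiv-x$ modulo $L^m$. Taking $t$ times the inclusion and $t^2$ anti-isometries then gives $(t^m-t^2)x\in L^m$. If $t$ is a primitive root modulo $p$, this shows $x\in L^m$.

Now let $e$ be a primitive idempotent of the semisimple algebra $\F_pS_m$, and put $T:=e\bar V^{\otimes m}$. For $0\ne x\in T(V_g)$, choose coordinate functions $f_s$ with $(f_1\otimes\dots\otimes f_m)(x)\ne0$. For $I\subset\{1,\dots,m\}$, the map $\iota_I(v):=v+\sum_{s\in I}f_s(v)a_{g+s}$ is isometric. The sum $\sum_I(-1)^{|I|}\iota_I(x)$ is nonzero, and is a combination of permutations of $a_{g+1}\otimes\dots\otimes a_{g+m}$. Such combinations in $T$ form the module $e\F_pS_m$, which is simple under permutations of the handles. So $x$ generates a submodule containing $eL^m=eK^m$, and $eK^m$ is simple. Finally, $\bar V^{\otimes m}/K^m$ embeds in a sum of copies of $\bar V^{\otimes(m-2)}$. The lemma follows by induction on $m$.
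\end{proof}

The second lemma is a form of a theorem of Djament \cite{Dj}. We give a direct proof.
\begin{lemma}\label{acyclic}
$H_i(\mathcal{A};\bar V_\infty^{\otimes m})=0$ for $0<i<p-1$.
\end{lemma}
\begin{proof}
For a free abelian group $U$ of finite rank, let $\mathcal{S}(U)$ be the disjoint union over $g$ of the homotopy quotients of the sets $V_g\otimes U$ by $\Gamma_g$. Orthogonal sum makes it a homotopy commutative monoid. An element of $V_g\otimes U$ is a map $U^\vee\to V_g$, and pulling back the form gives a homomorphism
\[\mathcal{S}(U)\to\mathcal{S}(0)\times\Lambda^2U.\]
We claim that it is an equivalence after group completion. By passing to retracts, we may assume that the rank of $U$ is an even number $2r$. Every form on $U^\vee$ occurs, so it suffices to look over one unimodular form. The objects over it are the isometric embeddings $V_r\to V_g$. For each $g\ge r$ they form one orbit, with stabilizer $\Gamma_{g-r}$. The transition maps between these stabilizers, and their maps to $\Gamma_g$, are conjugate to the standard inclusions. So the claim follows from the group completion theorem \cite{MS}.

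Apply this in each degree to the simplicial group $U\otimes\widetilde\Z[S^1]$, with $U=\Z^m$. Its exterior square is a $K(U',2)$, where $U'$ is the divided square of $U$ \cite[I.4.3.2]{Il}. Realization commutes with the classifying space of a monoid. We obtain a homology equivalence from $B((V_\infty\otimes U)\rtimes\Gamma_\infty)$ to $B\Gamma_\infty\times K(U',2)$. Taking homotopy fibers over $B$ gives a spectral sequence, natural in $U$,
\[E^2_{i,j}=H_i(\mathcal{A};\Lambda^j(\bar V_\infty\otimes U))\Longrightarrow H_{i+j}(K(U',2)).\]
Let the diagonal matrices $(t_1,\dots,t_m)$ with entries prime to $p$ act. The character $t_1\cdots t_m$ occurs in row $m$, as $H_i(\mathcal{A};\bar V_\infty^{\otimes m})$, and otherwise only in rows $j\ge m+p-1$. So this group survives to $E^\infty$ when $i<p$. A scalar $t$ acts on it by $t^m$, and on $H_{m+i}(K(U',2))$ by $t^{m+i}$. Hence it vanishes for $0<i<p-1$.
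\end{proof}

\begin{proof}[Proof of Proposition \ref{tensor}]
For the vanishing in (1), we may take $V=0$ and $F=L$ simple. Use the exact sequence
\[H_{i+1}(\mathcal{A};T/L)\to H_i(\mathcal{A};L)\to H_i(\mathcal{A};T),\]
Lemma \ref{acyclic}, and induction on $n$. The formula for $\Phi_i$ then follows from the fibration $\mathcal{A}\to B\Gamma_\infty\to B$.

In particular, $\Phi_1$ vanishes on $\C_n$, so $\Phi_0$ is exact. It preserves $\C_n$, since $\Phi_0\bar V^{\otimes m}$ is a sum of tensor powers of order at most $m$. For $F':=\ker\eta$, the map $\Phi_0F'\to\Phi_0F$ is injective, so $F'\to\Phi_0F'$ is zero. By Lemma \ref{phi}, $F'$ is negligible. This proves (2).

In (3), put again $F':=\ker\eta$. Then $F/F'\in\C_n$, so $\Phi_0F'\subset\Phi_0F$ lies in $\C_n$. Since $F'$ has smaller degree than $F$, we finish by induction.
\end{proof}

\subsection{Lie algebra homology}
Let $\theta$ be the tautological matrix of $1$-cochains on $\g$, so that $\partial\theta=-\theta^2$. Put $\omega_i:=\tr\theta^{4i-1}$, and let $\Omega$ be the exterior algebra on the $\omega_i$. The next proof follows the method of Loday and Procesi \cite{LP}.
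\begin{lemma}\label{lie}
\begin{enumerate}
\item Let $g$ be large. Then $H^j(\g)=\Omega^j$ for $j\le N$. For $j\le N+1$, no nonzero $\Gamma_g$-invariant $j$-cochain is a coboundary. The algebra $\Lambda^*\g^\vee$ is $\Omega$-free in degrees at most $N$.
\item Let $F$ be a submodule of a finite sum of tensor powers of order at most $n$, with $\Phi_0F(0)=0$. Then $H_i(\g;F)$ is negligible if $2i+2+n<p$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $F$ be any subquotient of such a sum, let $2i+2+n<p$, and evaluate on $V_\infty$. The Lie algebra acts trivially on $H_i(\g;F)$, hence so do the transvections. By exactness of coinvariants, $H_i(\g;F)$ is the homology of $(\Lambda^*\g\otimes F)_{\Gamma_\infty}$.

Take first $F=\bar V^{\otimes m}$. Sorting matchings into cycles and paths gives a basis of the invariant cochains. Each basis element is a product of traces $\tr\theta^r$ and of one factor $\langle v_s,\theta^rv_{s'}\rangle$, $r\ge0$, for each pair $s<s'$ of a perfect matching of $\{1,\dots,m\}$. By cyclic symmetry and transposition, only traces with $r\equiv3\bmod4$ occur, and these are closed. The differential sends $\langle v_s,\theta^rv_{s'}\rangle$ to $\pm\langle v_s,\theta^{r+1}v_{s'}\rangle$ for odd $r$, and to zero for even $r$. So the kernel of the natural surjection
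\[(\Lambda^*\g\otimes F)_{\Gamma_\infty}\to(\Lambda^*\g)_{\Gamma_\infty}\otimes F_{\Gamma_\infty}=\Omega^\vee\otimes\Phi_0F(0)\]
is exact in degree $i$.

This statement extends to all $F$ by induction on $n$ and Lemma \ref{simple}. Indeed, for a simple $L$ we need it for $T$ in degree $i$ and for $T/L\in\C_{n-2}$ in degree $i+1$, and the number $2i+2+n$ is unchanged. This proves (2).

Since $2N+2<p$, it also proves the first assertion of (1). The differential of $(\Lambda^*\g)_{\Gamma_\infty}$ is zero. By exactness of coinvariants, the $j$-cycles map onto $(\Omega^j)^\vee$ for $j\le N+1$, which is the second assertion.

For the third, note that $\Phi_0(\Lambda^*\g)(V)^\vee$ is free graded-commutative in our range. Its generators are the linear forms on $\operatorname{Sym}^2\bar V$, the paths through $V_\infty$ with both ends in $V$, and the traces over $V_\infty$. Each $\omega_i$ is such a trace plus a polynomial in the generators of the first two kinds. So Corollary \ref{free} applies.
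\end{proof}

\section{The level $d$ congruence subgroup of the symplectic group}\label{symp}
In this section, we relate $\Gamma_g[d]$ to the space $X_d$.

Let $E:=MTSO(2)$. The theorem of Madsen and Weiss \cite{MW} says that $B\mathcal{M}_\infty^+\simeq\Omega_0^\infty E$. The spectrum $E$ has one cell in each even dimension from $-2$ on, and the first $p$-torsion in the stable stems is in degree $2p-3$. So for a lattice $V$, the space $\Omega_0^\infty(E\wedge BV_+)$ is $p$-locally a product of spaces $K(\Z,n)$ through degree $2p-6\ge N+3$. In this range, its cohomology is free graded-commutative on the spaces of twisted Miller--Morita--Mumford classes
\begin{equation}\label{kappa}
\kappa_{e^m}(v_1\wedge\dots\wedge v_r),\qquad v_s\in V^\vee,\quad\text{of degree }2m+r-2>0.
\end{equation}
For $V=0$, these are the classes $\kappa_i=\kappa_{e^{i+1}}$ of degree $2i$.

Let $J$ be the homotopy fiber of $B\mathcal{M}_\infty^+\to B$, and form the homotopy pullback
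\[Z_d:=B\Gamma_g[d]\times_BB\mathcal{M}_\infty^+.\]
There is a map $B\M[d]\to Z_d$ over $B\Gamma_g[d]$, which restricts to a map $B\I\to J$ on fibers. By homological stability \cite{Har,Ch}, the maps $B\M\to Z_1\to B\mathcal{M}_\infty^+$ are homology isomorphisms in any fixed range of degrees for large $g$.

Let $q$ be the largest power of $p$ dividing $d$. If $q>1$, we regard $\theta$ as the homomorphism $\gamma\mapsto(\gamma-1)/q\bmod q$ on $\Gamma_g[d]$. This gives a ring homomorphism $\Lambda^*\g^\vee\to H^*(Z_d)$. We will prove:
\begin{proposition}\label{Zd}
For large $g$ and $d\ge2$, there is a map $Z_d\to X_d$ with the following effect on $H^*$ in degrees at most $N$. If $q=1$, it is an isomorphism. If $q>1$, it has the form
\[H^*(X_d)=\Omega\otimes S\longrightarrow\Lambda^*\g^\vee\otimes S=H^*(Z_d)\]
for a graded algebra $S$, and is induced by the inclusion of $\Omega$.
\end{proposition}

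\subsection{Completed cohomology}
Put $K_\ell:=\Sp(2g;\Z_\ell)$ and $K:=\prod_{\ell\mid d}K_\ell$. The group $K$ acts on
\[\tH^j(g):=\varinjlim_nH^j(\Gamma_g[d^n]),\qquad\tH^j(Z):=\varinjlim_nH^j(Z_{d^n}).\]
Its dense subgroup $\Gamma_g$ is perfect for $g\ge3$. So an action of $K$ is trivial if it is trivial on the quotients of a finite filtration. The following lemma is the symplectic analogue of the theorem of Calegari and Emerton \cite{CE}, and we adapt their argument.
\begin{lemma}\label{completed}
For large $g$ and $j\le N+1$, the group $K$ acts trivially on $\tH^j(g)$ and on $\tH^j(Z)$.
\end{lemma}
\begin{proof}
Suppose first that $p\mid d$. We show by induction on $j$ that, for large $g$, the action on $\tH^j(g)$ is trivial and the restriction $\rho:\tH^j(g)\to\tH^j(g-1)$ is bijective.

The group $\Gamma_g$ acts on the semisimplicial set of isotropic unimodular sequences in $V_g$, transitively on $r$-simplices. The connectivity of this set, and of its analogue over any $\Z/n$, tends to infinity with $g$, uniformly in $n$ \cite{MK}. The stabilizer of an $r$-simplex is $U\rtimes\Gamma_{g-r-1}$ with $U$ unipotent. Since $p\mid d$, the limit of the groups $H^s(U\cap\Gamma_g[d^n])$ vanishes for $s>0$. So the stabilizer has the same completed cohomology as $\Gamma_{g-r-1}$, and $U$ acts trivially on it.

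Use coefficients in the locally constant functions $K\to\F_p$. We get a spectral sequence converging to $\tH^*(g)$ in low degrees, in which $E_1^{r,s}$ is induced from $\tH^s(g-r-1)$. By induction, a row $s<j$ is the limit of the cochain complexes of the analogous sets over $\Z/d^n$, with constant coefficients. So it is exact for small $r>0$, and $\tH^j(g)=E_2^{0,j}$. In particular, a class $x$ is determined by the classes $\rho(\gamma x)$, $\gamma\in K$.

The map $\rho$ is invariant under the unipotent radicals of the stabilizers of both $a_g$ and $b_g$. These two subgroups generate $\Gamma_g$. Hence $\rho(\gamma x)=\rho(x)$ for all $\gamma$, so $\rho$ is injective and $K$ acts trivially. The same holds in genus $g-1$ and $g-2$, and then $E_2^{0,j}=\tH^j(g-1)$. This completes the induction.

If $p\nmid d$, apply the result for $pd$ and the Hochschild--Serre spectral sequence for $K_p$. For $\tH^j(Z)$, use the Serre spectral sequence with $E_2=\tH^*(g)\otimes H^*(J)$.
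\end{proof}

\subsection{The $\ell$-adic symplectic groups}
Put $G_{p,i}:=\Z_p$, and $G_{\ell,i}:=\Z_p/(\ell^{2i}-1)$ for $\ell\ne p$. For a class with coefficients in $\Z/p^a$, $a\ge1$, we denote by $\beta$ its Bockstein for $\F_p\to\Z/p^{a+1}\to\Z/p^a$. If $q>1$, the level $q$ subgroup $K_p[q]$ is uniform. So $H^*(K_p[q])=\Lambda^*\g^\vee$, by Lazard \cite{La}.
\begin{lemma}\label{local}
For large $g$, there are classes $x_{\ell,i}\in H^{4i-1}(K_\ell;G_{\ell,i})$, defined when $4i-1\le N+2$ and $G_{\ell,i}\neq0$, with the following properties.
\begin{enumerate}
\item In degrees at most $N+2$, the ring $H^*(K_\ell)$ is free graded-commutative on their reductions, together with the $\beta x_{\ell,i}$ if $\ell\ne p$.
\item If $q>1$ and $4i-1\le N+1$, then $x_{p,i}$ restricts on $K_p[q]$ to $q^{4i-1}p^{-2i}w_i$, for a $\Z_p$-class $w_i$ which reduces to $\omega_i$.
\end{enumerate}
\end{lemma}
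\begin{proof}
Homological stability holds for $\Sp(2g;\Z/\ell^n)$ uniformly in $\ell^n$ \cite{MK}. So we may work with the infinite loop spaces $B\Sp(\Z/\ell^n)^+$.

For $\ell\ne p$, we may take $n=1$. The $p$-primary homotopy groups are then $G_{\ell,i}$ in degree $4i-1$, and zero in other degrees \cite{FP}.

For $\ell=p$, the higher Witt groups of $\Z/p^n$ are $2$-primary. By Karoubi \cite{Kar}, the $p$-primary homotopy groups are the parts of $K_*(\Z/p^n)$ fixed by duality. The limit of these $K$-groups is $K_*(\Z_p;\Z_p)$ \cite{Pa}. In our range, it vanishes in positive even degrees and is $\Z_p$ in degree $2r-1$, where duality acts by $(-1)^r$. Moreover, for $r\ge2$ the Chern class identifies it with $H^1(\Q_p;\Z_p(r))$ \cite{HM}. So in the limit the homotopy groups are again the $G_{p,i}$.

A $p$-local infinite loop space has no $k$-invariants in our range. This gives (1), with primitive classes $x_{\ell,i}$ dual to the homotopy groups.

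For (2), put $r=2i$. Let $z\in H^{2r-1}(\GL(n;\Z_p);\Q_p)$ correspond under Lazard's isomorphism to the Lie cocycle $\sum_\sigma\operatorname{sgn}(\sigma)\tr(X_{\sigma(1)}\cdots X_{\sigma(2r-1)})$. Huber and Kings \cite{HK} prove that evaluation of $z$, followed by the Bloch--Kato exponential $\Q_p\to H^1(\Q_p;\Q_p(r))$, is the Chern class. This holds up to factorials which are units here. The exponential maps $p^r\Z_p$ onto $H^1(\Q_p;\Z_p(r))$ for $2\le r\le p-2$ \cite[Theorem 4.2]{BK}. Since $z$ is primitive, we may take $x_{p,i}=p^{-2i}z$.

By Huber, Kings and Naumann \cite{HKN}, Lazard's isomorphism comes from a natural isomorphism
\[H^*(K_p[q];\Z_p)\cong H^*(q\g_{\Z_p};\Z_p),\qquad\g_{\Z_p}:=\mathfrak{sp}(2g;\Z_p),\]
compatible with products and with reduction modulo $p$. The right side is computed by the cochain complex of $\g_{\Z_p}$ with differential $q\partial$. In this complex, $z$ is $q^{4i-1}$ times the invariant class $w_i$ of $\tr\theta^{4i-1}$. Thus $x_{p,i}-q^{4i-1}p^{-2i}w_i$ is an invariant torsion class.

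By Lemma \ref{lie}(1), all classes of $H^{4i-2}(\g)$ lift to $\Z_p$, so $H^{4i-1}(\g_{\Z_p};\Z_p)$ is torsion-free. The torsion subgroup of $H^{4i-1}(K_p[q];\Z_p)$ is therefore $C/qC$, where $C$ is the group of coboundaries of $\g_{\Z_p}$. Here $C/pC$ is the group of coboundaries of $\g$, which has no nonzero invariants by Lemma \ref{lie}(1). So the torsion class is zero.
\end{proof}

\subsection{Proof of Proposition \ref{Zd}}
Let $\ell\mid d$ and $4i-2\le N$, and represent $x=x_{\ell,i}$ by a normalized continuous cocycle. The $p$-local homology of $Z_1$ is free and even in our range. So $x=\delta\xi$ for a cochain $\xi$ on $Z_1$.

On the level $d$ subgroup $K[d]$, we can write $x=\delta\zeta$ if $\ell\ne p$, since $K_\ell[d]$ is a pro-$\ell$ group. If $\ell=p$, we can write $x=\delta\zeta+q^{4i-1}p^{-2i}w_i$. In both cases $\zeta$ is normalized and continuous. Then $\xi-\zeta$ defines a class $y_{\ell,i}$ of degree $4i-2$ on $Z_d$. Its coefficient group is $G_{\ell,i}$ or $\Z/q^{4i-1}p^{-2i}$, which is the $p$-part of the $\ell$-summand of $A_i(d)$. By construction,
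\begin{equation}\label{betay}
\beta y_{p,i}=-\omega_i.
\end{equation}
These classes and the $\kappa_i$ define the map $Z_d\to X_d$. On the remaining factors we take constant maps.

Let $S$ be the free graded-commutative algebra on the $\kappa_i$, the reductions of the $y_{\ell,i}$, and the $\beta y_{\ell,i}$ with $\ell\ne p$. We claim that $S\to\tH^*(Z)$ is bijective in degrees at most $N$. By Lemma \ref{completed}, there is a spectral sequence
\[E_2=H^*(K)\otimes\tH^*(Z)\Longrightarrow H^*(Z_1).\]
With finite coefficients, $\zeta$ vanishes on a small enough open subgroup. So $y_{\ell,i}$ transgresses to $x_{\ell,i}$, and for $\ell\ne p$ their Bocksteins transgress to each other up to sign. Consider the model spectral sequence $H^*(K)\otimes S$ with these transgressions. It maps to $E$. By Lemma \ref{local}(1), it is a product of Koszul complexes, and only $\F_p[\kappa_1,\kappa_2,\dots]$ survives in total degrees at most $N+1$.

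Suppose the claim holds below degree $n$, where $1\le n\le N$. Then the rows below $n$ agree in the two spectral sequences. They contribute nothing in total degree $n$, so $H^n(Z_1)$ injects into $\tH^n(Z)$. What remains of them in total degree $n+1$ is killed by row $n$ in the model, and hence also in $E$. So the differentials identify $S^n/H^n(Z_1)$ with $\tH^n(Z)/H^n(Z_1)$. This proves the claim.

All classes of $S$ are defined on $Z_d$. By the Leray--Hirsch theorem, $H^*(Z_d)=H^*(K[d])\otimes S$ in degrees at most $N$. Here $H^*(K[d])$ is $\F_p$ if $q=1$, and $\Lambda^*\g^\vee$ if $q>1$. On the other hand, $H^*(X_d)$ is freely generated in this range by the generators of $S$ and the $\beta y_{p,i}$. The proposition now follows from (\ref{betay}). \qed

\section{The Torelli group modulo $p$}\label{torelli}
In this section, we compare $B\I$ with $J$. Let $W^*$ be the free graded-commutative $\Z_{(p)}$-algebra on the lattices of symbols (\ref{kappa}) for $V=V_g$. It maps to $H^*(\I;\Z_{(p)})$. Put
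\[Q^*:=H^*(\I)\otimes_{H^*(J)}\F_p.\]
\begin{proposition}\label{tor}
Let $g$ be large.
\begin{enumerate}
\item In degrees at most $N$, the module $H^*(\I)$ is free over $H^*(J)$, and $W^*\to Q^*$ is surjective.
\item $H^i(\g;Q^j)=0$ for $j\ge1$ and $i+j\le k$.
\item $\sum_j\dim Q^j\,t^j\equiv P_g(t)\prod_{i\ge1}(1-t^{4i})\pmod{t^{k+1}}$.
\end{enumerate}
\end{proposition}

\subsection{Finiteness of the degree}
The groups $H_n(\I;\Z)$ form a module $\mathcal{H}_n$. We use three known results.
\begin{itemize}
\item[(a)] For $g\ge n+2$, the group $\mathcal{H}_n(V_g)$ is finitely generated, and transvections act on it unipotently (Gaifullin \cite{Ga}).
\item[(b)] Call $F$ \emph{polynomial} if, in all but finitely many genera, some $D^rF$ vanishes and the maps $D^iF\to\Sigma D^iF$, $i<r$, are injective. If $\mathcal{H}_j$ is polynomial for all $j<n$, then $\mathcal{H}_n$ is generated in bounded genus (Miller, Patzt and Wilson \cite{MPW}; see also \cite[Theorem 3.25]{Ba}).
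\item[(c)] Let $\mathcal{P}_g\subset\mathcal{M}_\infty$ be the subgroup fixing $V_g\subset V_\infty$ pointwise. The natural map $B\mathcal{P}_g\to\Omega_0^\infty(E\wedge BV_{g+})$ is a homology isomorphism.
\end{itemize}
Statement (c) is \cite[Theorem 1.5]{GRW} for the tangential structure $BSO(2)\times BV_g$. Indeed, $B\mathcal{P}_g$ is a component of the stable moduli space of surfaces with a $\pi_1$-surjective map to $BV_g$.

The group $\mathcal{P}_g$ is an extension of the symplectic group of $V_g^\perp$ by $\mathcal{I}_\infty$. So (c) gives a spectral sequence of modules
\begin{equation}\label{ss}
E^2_{i,j}=\Phi_i\mathcal{H}_j(V)\Longrightarrow T_{i+j}(V):=H_{i+j}(\Omega_0^\infty(E\wedge BV_+);\Z),
\end{equation}
and likewise with coefficients in $\F_p$.

\begin{lemma}\label{degree}
The module $\mathcal{H}_n$ is tame and has finite degree.
\end{lemma}
\begin{proof}
Let $V=U_0\oplus\dots\oplus U_r$. The stable splitting of $BV_+$ decomposes $\Omega_0^\infty(E\wedge BV_+)$ into the product, over $I\subset\{1,\dots,r\}$, of the spaces $\Omega_0^\infty(E\wedge BU_{0+}\wedge\bigwedge_{s\in I}BU_s)$. The reduced homology of this factor vanishes below degree $\max(1,|I|-2)\ge|I|/3$. Hence $D^rT_n=0$ for $r>3n$.

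Suppose the lemma holds for $j<n$. By Remark \ref{uniform}, these $\mathcal{H}_j$ are polynomial. So $\mathcal{H}_n$ is tame by (a) and (b). By Lemma \ref{phi}, the rows below $n$ in (\ref{ss}) have finite degree, and so does $T_n$. Hence $\Phi_0\mathcal{H}_n$ has finite degree. Thus $\Phi_0D^r\mathcal{H}_n=0$ for some $r$, and $D^r\mathcal{H}_n$ is negligible by Lemma \ref{detect}.
\end{proof}

\subsection{Proof of Proposition \ref{tor}}
Put $F_j(V_g):=H_j(\I)$, and let $\bar T_j$ be the mod $p$ version of $T_j$. By (\ref{kappa}), for $j\le N$ the module $\bar T_j$ is a summand of a sum of tensor powers of order at most $3j$.

We show by induction that $F_j\in\C_{3j}$ for $j\le N$. If $j\le N$ and $i+j\le N+1$, then $i<p-1-3j/2$, because $p>3N\ge 3N/2+2$. So Proposition \ref{tensor}(1) and (2) apply to the sources of all differentials into $\Phi_0F_j$ in the mod $p$ version of (\ref{ss}). Hence $\Phi_0F_j\in\C_{3j}$. By Lemma \ref{degree} and Proposition \ref{tensor}(3), we get $F_j\in\C_{3j}$.

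Let $Y_g$ be the homotopy fiber of $B\mathcal{P}_g\to B$. There is a fibration $B\mathcal{I}_\infty\to Y_g\to\mathcal{A}$. By Proposition \ref{tensor}(1), it gives $\Phi_0F_j(V_g)=H_j(Y_g)$ for $j\le N$. The space $\Omega_0^\infty(E\wedge BV_+)$ is the product $\Omega_0^\infty E\times\Omega_0^\infty(E\wedge BV)$, and its map to $B$ factors through the first factor. Since $B$ is simply connected, (c) gives
\begin{equation}\label{product}
\Phi_0F_j(V)=H_j\bigl(J\times\Omega_0^\infty(E\wedge BV)\bigr)\qquad(j\le N).
\end{equation}
The classes coming from $J$ extend over $Y_0$, so they are $\Gamma_\infty$-invariant. Thus $H^*(J)$ acts naturally on $\bigoplus F_j(V)^\vee$. Corollary \ref{free} and (\ref{product}) give the freeness in (1).

The dual of $Q^j$ is the value on $V_g$ of the module
\[Q_j:=\ker\Bigl(F_j\to\bigoplus_{i>0}H_i(J)\otimes F_{j-i}\Bigr).\]
By exactness of $\Phi_0$ and (\ref{product}), we have $\Phi_0Q_j(V)=H_j(\Omega_0^\infty(E\wedge BV))$. Since $\eta$ is injective, so is $Q_j\to\bar T_j$. Dually, $W^j\to Q^j$ is surjective for large $g$. This proves (1). Moreover, $\Phi_0Q_j(0)=0$ for $j\ge1$. If $i+j\le k$, then $2i+2+3j<p$, so Lemma \ref{lie}(2) gives (2).

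For (3), lift a basis of $Q^*$ to $W^*$. Multiplication gives a map from a sum of shifts of $C^*(J;\Z_{(p)})$ to $C^*(\I;\Z_{(p)})$, which is an isomorphism on mod $p$ cohomology in degrees at most $N$. The homology groups involved are finitely generated, so the rational Betti numbers agree in degrees at most $k$. The ring $H^*(B;\Q)$ is polynomial \cite{Bo}, on generators which pull back to nonzero multiples of $\kappa_1,\kappa_3,\dots$ \cite{Mo}. Hence $H^*(J;\Q)=\Q[\kappa_2,\kappa_4,\dots]$, and (3) follows. \qed

\section{Proof of Theorem \ref{main}}\label{proof}
Both sides of the theorem are finitely generated $R$-modules. So it suffices to compare their localizations at each $p>3N$. Let $g$ be large, and recall that $q$ is the $p$-part of $d$.

\subsection{The case $p\mid d$}
The classes (\ref{kappa}) come from integral classes of $\M$ with twisted coefficients \cite{Kaw}. Their products give a class in $H^j(\M;(W^j)^\vee)$ for each $j\le N$. The group $\M[d]$ acts trivially on $W^j/q$, so we may pair this class with any $w\in W^j$ modulo $q$. Together with $\theta$, this defines a homomorphism
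\[\mu:\Lambda^*\g_{\Z_{(p)}}^\vee\otimes W^*\to H^*(\M[d];\Z/q)\]
in degrees at most $N$.

Compare the Serre spectral sequences of $B\M[d]$ and $Z_d$ over $B\Gamma_g[d]$. Proposition \ref{tor}(1) gives:
\begin{lemma}\label{LH}
If $p\mid d$, then $H^*(\M[d])$ is a free $H^*(Z_d)$-module in degrees at most $N$. The reductions of the classes $\mu(w)$ form a basis, when $w$ runs over lifts of a basis of $Q^*$.
\end{lemma}

The next lemma is a twisted form of a calculation of Browder and Pakianathan \cite{BP}.
\begin{lemma}\label{bock}
We have $\beta\mu(c)=\mu(\partial c)\bmod p$, where $\partial$ is the Lie algebra differential.
\end{lemma}
\begin{proof}
If $\gamma=1+qx$ and $\gamma'=1+qx'$, then $\gamma\gamma'=1+q(x+x'+qxx')$. So $\beta\theta=-\theta^2$. The Bockstein of $w\in H^0(\M[d];W^j/q)$ is the cocycle $\gamma\mapsto(\gamma w-w)/q$, which equals $\theta(\gamma)w$ modulo $p$. The twisted class is integral, so its Bockstein vanishes. The lemma follows from the Leibniz rule.
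\end{proof}

By Lemma \ref{LH}, Proposition \ref{Zd} and Lemma \ref{lie}(1), the module $H^*(\M[d])$ is free over $H^*(X_d)$ in degrees at most $N$. Filter its space of generators $H^*(\M[d])\otimes_{H^*(X_d)}\F_p$ by the degree in $W^*$. The associated graded space is
\[\mathcal{D}:=(\Lambda^*\g^\vee\otimes Q^*)\otimes_\Omega\F_p.\]
By Proposition \ref{tor}(3), its Poincar\'e series is the right side of (\ref{nj}). It carries the differential $\partial$, which preserves the degree in $Q^*$.

\begin{lemma}\label{exact}
The complex $\mathcal{D}$ is exact in total degrees $1,\dots,k$.
\end{lemma}
\begin{proof}
By Lemma \ref{lie}(1) and Proposition \ref{tor}(2), the complex $\Lambda^*\g^\vee\otimes Q^*$ has cohomology $\Omega$ in degrees at most $k$. No nonzero element of $\Omega^{k+1}$ is a coboundary in it. Filtering by the degree in $\Omega$ gives a spectral sequence starting from $\Omega\otimes H^*(\mathcal{D})$. Take a nonzero class of least positive degree $j\le k$ in $H^*(\mathcal{D})$. It would either survive or kill a nonzero element of $\Omega^{j+1}$, and both are impossible.
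\end{proof}

Choose bihomogeneous elements $c_\alpha\in\Lambda^*\g_{\Z_{(p)}}^\vee\otimes W^*$, of total degrees between $1$ and $k$, whose images form a basis of a complement to the cocycles of $\mathcal{D}$. By Lemma \ref{exact}, the elements $1,c_\alpha,\partial c_\alpha$ are independent in $\mathcal{D}$, and span it in degrees at most $k$. By (\ref{nj}), exactly $n_j$ of the $c_\alpha$ have degree $j$.

Let $\mathcal{W}$ be the direct sum of $\Z_{(p)}$ in degree $0$ and, for each $\alpha$, the chain complex $\Z_{(p)}\xrightarrow{q}\Z_{(p)}$ in degrees $|c_\alpha|+1$ and $|c_\alpha|$. The augmentation and the classes $\mu(c_\alpha)$ define a chain map to $\mathcal{W}$. Using the diagonal, we obtain
\[f:C_*(B\M[d];\Z_{(p)})\to C_*(X_d;\Z_{(p)})\otimes\mathcal{W}.\]
On mod $p$ cohomology, $f$ induces a map from a free $H^*(X_d)$-module, which sends the basis to the classes $1$, $\mu(c_\alpha)$ and $\beta\mu(c_\alpha)$. By Lemma \ref{bock}, their leading terms in $\mathcal{D}$ are $1$, $c_\alpha$ and $\partial c_\alpha$. So this map is bijective in degrees at most $k$, and injective in degree $k+1$.

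Hence the mapping cone of $f$ has no mod $p$ homology in degrees at most $k+1$. By finite generation, it has no $\Z_{(p)}$-homology in those degrees either. We conclude that
\[H_k(\M[d];\Z_{(p)})\cong H_k(X_d;\Z_{(p)})\oplus\bigoplus_{j=1}^kH_{k-j}(X_d;\Z/q)^{n_j}.\]

\subsection{The case $p\nmid d$}
Now $R/d$ has no $p$-part. By Proposition \ref{Zd}, it suffices to show that $H^j(Z_d,B\M[d])=0$ for $j\le N+1$.

Apply Lemma \ref{LH} to the levels $(pd)^n$. The reductions of the classes $\mu(w)$ are already defined at level $p$. With Lemma \ref{completed}, this shows that $K=\prod_{\ell\mid d}K_\ell$ acts trivially on $\varinjlim H^j(\M[(pd)^n])$ for $j\le N$. By the Hochschild--Serre spectral sequence for $K_p$, it also acts trivially on $\varinjlim H^j(\M[d^n])$. Using Lemma \ref{completed} again, it acts trivially on
\[\varinjlim_nH^j(Z_{d^n},B\M[d^n])\qquad(j\le N+1).\]
The first nonzero group among these would therefore equal $H^j(Z_1,B\M)$, which is zero for large $g$. So they all vanish, and the spectral sequence for $K[d]$ gives $H^j(Z_d,B\M[d])=0$ for $j\le N+1$.

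All our bounds on $g$ depend only on $k$. This completes the proof of Theorem \ref{main}. \qed

\end{document}
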